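\documentclass[11pt]{amsproc}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ogrp}{O}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
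\newtheorem{fact}{Fact}

\title[Word maps are eventually surjective]{Word maps on compact simple groups\\ of type $C$ and $D$ are eventually surjective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $w$ be a non-trivial word. We prove that the word map of $w$ is surjective on the compact simple groups $\PSp(n)$ and $\PSO(2n)$ for all sufficiently large $n$. This establishes Larsen's conjecture for the centre-free groups of type $C$ and $D$. More precisely, an element of $\Sp(n)$ or $\SO(n)$ is a value of $w$ as soon as $C(\varepsilon,w)$ of its eigenvalues have distance at least $\varepsilon$ from $-1$. We also show that $w$ is surjective on every compact connected simple Lie group of type $B$, $C$, or $D$ whose rank is divisible by a certain power of two depending on $w$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

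A word $w$ in the free group $\F_d$ defines a map $G^d\to G$ on every group $G$ by substitution. We write $w(G)$ for its image. On a fixed compact Lie group this image can be very small: Thom \cite{thom} found non-trivial words all of whose values lie in a prescribed neighbourhood of the identity. In 2008, Larsen conjectured that the opposite happens when the word is fixed and the group grows. Namely, a non-trivial word should be surjective on the compact connected simple groups of sufficiently large rank; see \cite{ET,ST}, and \cite{GKP} for a survey of the area.

The commutator is surjective by a theorem of Got\^o \cite{goto}. Elkasapy and Thom \cite{ET} extended his method to all words in $\F_2\setminus\F_2''$ and obtained surjectivity on $\SU(n)$ for infinitely many $n$. Further special families of words on $\SU(2)$ are treated in \cite{rani,yadav}. For arbitrary non-trivial words, Hui, Larsen, and Shalev \cite{HLS} showed that in large rank every element is a product of two word values. Schneider and Thom \cite{ST} showed that $w(\U(n))$ becomes dense in the normalized rank metric. To our knowledge, no infinite family of compact simple Lie groups was known on which every non-trivial word is eventually surjective.

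In this article, we prove that two of the four classical families have this property. Throughout, $\Sp(n)$ is the compact symplectic group of rank $n$, and $\PSp(n)$ resp.\ $\PSO(2n)$ is the quotient of $\Sp(n)$ resp.\ $\SO(2n)$ by $\{\pm1\}$.

\begin{theorem}\label{thm:main}
Let $w\in\F_d$ be a non-trivial word. There exists an integer $n(w)$ such that $w$ is surjective on $\PSp(n)$ and on $\PSO(2n)$ for all $n\geq n(w)$.
\end{theorem}

This follows from a statement about the matrix groups themselves, which also covers type $B$. Eigenvalues are taken in the natural complex representation and counted with multiplicity.

\begin{theorem}\label{thm:eigen}
Let $w\in\F_d$ be a non-trivial word and $\varepsilon>0$. There exists an integer $C(\varepsilon,w)$ with the following property. If $G$ is one of the groups $\Sp(n)$, $\SO(n)$, and $g\in G$ has at least $C(\varepsilon,w)$ eigenvalues $\lambda$ with $\abs{\lambda+1}\geq\varepsilon$, then $g\in w(G)$.
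\end{theorem}

Along an arithmetic progression of ranks, no condition on the element or on the centre is needed.

\begin{theorem}\label{thm:div}
Let $w\in\F_d$ be a non-trivial word. There exists a power of two $k=k(w)$ such that $w$ is surjective on $\Sp(n)$, $\Spin(2n)$, and $\Spin(2n+1)$, and hence on all their quotients, whenever $k$ divides $n$.
\end{theorem}

We now outline the proofs. Our starting point is the observation of \cite[Section~3]{ST} that, on monomial matrices, the word map is the coboundary map of a finite cover of the presentation complex of $\F_2/\langle\!\langle w\rangle\!\rangle$. In Section~\ref{sec:div} we construct an infinite cyclic cover of such a finite cover whose Alexander-type determinant is non-zero. We call it a strip. In the symplectic and orthogonal groups, the strip can be closed up with a twist by $-1$. This kills the second cohomology and gives Theorem~\ref{thm:div}.

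To reach the other ranks, we have to split off blocks of \emph{odd} rank from a given element. Here the cohomological obstruction is still present, and we remove it by allowing values in $\SU(2)$ inside bounded windows of the strip. For a general word we cannot compute the effect of such a window. Instead, the localization formula for circle actions \cite{AB,BGV} shows that there are curves of solutions which join different monomial solutions, and that these curves move the obstruction in every direction. This step is an equivariant relative of the degree argument of Gerstenhaber and Rothaus \cite{GR}. Finally, we regard the windows as the controls of a dynamical system on an odd number of copies of the strip and steer it into a closed orbit. The rank induction used for this is modelled on the accessibility argument of control theory \cite{krener}.

Our results do not settle type $A$. In type $B$, for ranks not divisible by $k(w)$, they leave out the elements whose spectrum is concentrated near $-1$. We return to this in Subsection~\ref{subsec:concl}.

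The article is organized as follows. In Section~\ref{sec:div}, we prove Theorem~\ref{thm:div} and reduce Theorems~\ref{thm:main} and~\ref{thm:eigen} to Proposition~\ref{prop:odd}, which concerns blocks of odd rank. Section~\ref{sec:small} proves this proposition for small angles. Section~\ref{sec:windows} studies the windows, and Section~\ref{sec:closing} uses them to treat the remaining angles.

\section{Ranks divisible by a power of two}\label{sec:div}

If $w\notin\F_d'$, then $w$ specializes to a non-trivial power word, so it is surjective on every compact connected Lie group. Otherwise, we embed $\F_d$ into $\F_2$, which can only decrease the word image. So from now on $\F=\F_2=\langle x,y\rangle$ and $1\neq w\in\F'$.

\subsection{Monomial matrices and connections}

Let $G_n$ stand either for $\Sp(n)$ or for $\SO(2n)$, the family being fixed. We identify $\T=\R/2\pi\Z$ with the standard maximal torus of $G_1$, and also with that of $\SU(2)$. Every element of $G_n$ is conjugate into $\T^n$, and so has a multiset of $n$ \emph{angles} in $[0,\pi]$. The angles determine the element up to conjugation in $\Sp(n)$ resp.\ $\Ogrp(2n)$, and such conjugation preserves $w(G_n)$. Call a multiset of $n$ angles \emph{attained} if the corresponding elements lie in $w(G_n)$. A disjoint union of attained multisets is attained.

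A \emph{$w$-set} is a set $X$ with a right action of $\F$ in which $w$ acts trivially. From each $c\in X$ there is an $x$-edge to $c.x$ and a $y$-edge to $c.y$. Reading $w$ from $c$ gives a closed path, the \emph{loop of $c$}. A \emph{$K$-connection} labels the edges by elements of a group $K$. Its \emph{holonomy} $\hol(c)$ is the ordered product of the labels along the loop of $c$, where a label is inverted if its edge is traversed backwards.

Suppose that $X$ is finite and $K$ is a matrix group. Let $g$ be the block monomial matrix which has the label of the $x$-edge at $c$ in position $(c,c.x)$, and define $h$ likewise from the $y$-edges. Then
\begin{equation}\label{eq:monomial}
w(g,h)=\diag(\hol(c))_{c\in X}.
\end{equation}
In particular, the angles of all holonomies of a $G_n$-connection on a finite $w$-set together form an attained multiset.

We regard a function $\alpha$ from $X$ to an abelian group as the connection with label $\alpha(c)$ on the $x$-edge at $c$ and trivial labels on the $y$-edges. Its holonomy is
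$$
(\delta\alpha)(c)=\sum_{g\in\F}a_g\,\alpha(c.g),\qquad\text{where}\qquad\frac{\partial w}{\partial x}=\sum_{g\in\F}a_gg
$$
is the Fox derivative.

\subsection{Strips}

A \emph{strip of width $m$} is a $w$-set $X=X_0\times\Z$ with $\abs{X_0}=m$ which has the following two properties. First, the action commutes with $\tau\colon(c,j)\mapsto(c,j+1)$. Viewing a function on $X$ as a sequence of vectors, we then have
$$
(\delta\alpha)(j)=\sum_iA_i\,\alpha(j+i)
$$
for finitely many integer matrices $A_i$. Second, writing $A(t)\coloneqq\sum_iA_it^i$, the Laurent polynomial $\Delta(t)\coloneqq\det A(t)$ is non-zero.

\begin{lemma}\label{lem:strip}
For every prime $q$, there is a strip whose width is a power of $q$.
\end{lemma}

\begin{proof}
Set $R_0\coloneqq\F$ and $R_{i+1}\coloneqq R_i^qR_i'$. These are normal subgroups of $q$-power index with trivial intersection. Let $i$ be maximal with $w\in R_i'$, and set $R\coloneqq R_i$. As $R_i''\subseteq R_{i+1}'$, we have $w\in R'\setminus R''$.

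The group $\Gamma\coloneqq\F/R'$ is torsion-free \cite{higman}, and it contains the free abelian group $R/R'$ with finite index. Hence $\Z[\Gamma]$ is a domain \cite{FS}. Since $w\notin R''$, the Fox derivatives $a=\partial w/\partial x$ and $b=\partial w/\partial y$ do not both vanish in $\Z[\Gamma]$; see \cite{fox}. The identity $a(x-1)+b(y-1)=0$ in $\Z[\Gamma]$ now shows that $a\neq0$.

Right multiplication by $a$ is therefore an injective endomorphism of the free left $\Z[R/R']$-module $\Z[\Gamma]$. So its determinant is non-zero. Choose a surjection $\varphi\colon R/R'\to\Z$ which is injective on the support of this determinant, and set $X\coloneqq\ker(\varphi)\backslash\Gamma$. The group $\Z$ acts freely on $X$ from the left with $[\F:R]$ orbits, and $\Delta$ is the image of the determinant under $\varphi$.
\end{proof}

Given a strip, write $X[a,b]\coloneqq X_0\times\{a,\dots,b\}$, and call the sets $\{c\}\times\Z$ \emph{rows}. Fix $r\geq1$ such that the loop of each point of $X[j,j]$ stays inside $X[j-r,j+r]$.

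\begin{lemma}\label{lem:close}
Let $\ell>2r$ and $\rho\in K$. Suppose that, in a $K$-connection on a strip $X$, the label of $\tau^\ell e$ is $\rho\,(\text{label of }e)\,\rho^{-1}$ for all edges $e$ starting in $X[-r,r]$. Then the holonomies at the points of $X[0,\ell-1]$ are the holonomies of a $K$-connection on the finite $w$-set $X/\langle\tau^\ell\rangle$.
\end{lemma}

\begin{proof}
We may assume that the relation holds for all edges, as this requires no change on $X[-r,\ell-1+r]$. Take $X[0,\ell-1]$ as a fundamental domain. If an edge starts there and ends in $\tau^{i\ell}X[0,\ell-1]$, multiply its label from the right by $\rho^i$. Along a path which is closed in $X$, the new labels have the same product as the old ones.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:div}}\label{subsec:div}

Take a strip whose width $m$ is a power of two. Let $\ell>2r$ be a power of two so large that no root of $\Delta$ satisfies $t^\ell=-1$. Consider the real functions $\alpha$ with $\alpha(j+\ell)=-\alpha(j)$. After complexification, $\delta$ acts on them as the direct sum of the matrices $A(t)$ with $t^\ell=-1$. So $\delta$ is bijective on this space.

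Let $\rho$ be a reflection in $\Ogrp(2)$, resp.\ an element of $\Sp(1)$ which inverts $\T$. By Lemma~\ref{lem:close} and \eqref{eq:monomial}, every element of $\T^{m\ell}$ is a value of $w$ on $\Ogrp(2m\ell)$ resp.\ $\Sp(m\ell)$. In the orthogonal case, the determinants of the two matrices do not depend on $\alpha$. Taking two copies of the construction, we see that every multiset of $k\coloneqq2m\ell$ angles is attained. This proves the theorem for $\Sp(n)$, $\SO(2n)$, and $\SO(2n+1)$.

Our pairs of matrices depend continuously on $a\in\R^n$, and their $w$-value is the image of $a$ in $\T^n$. Lift the pairs continuously to the spin group. Their $w$-values then fill a translate of the maximal torus by a central element, which is the maximal torus itself. \qed

\subsection{Reduction to blocks of odd rank}

The rest of the article is devoted to the following statement.

\begin{proposition}\label{prop:odd}
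For each $\theta\in[0,\pi)$, there is an integer $M$ such that every multiset of $M$ angles within distance $1/M$ of $\theta$ has an attained submultiset of odd size.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:eigen}]
By Proposition~\ref{prop:odd}, compactness, and the pigeonhole principle, there is an integer $C_0$ such that any $C_0$ angles in $[0,\pi-\varepsilon]$ contain an attained submultiset of odd size. Suppose that $g\in G_n$ has at least $kC_0$ angles in this interval. Then we find $k$ disjoint submultisets of this kind.

Their sizes are units in $\Z/k\Z$. The subset sums of $k$ units exhaust $\Z/k\Z$, since no proper non-empty subset is invariant under translation by a unit. So we can remove some of these submultisets in such a way that the number of remaining angles is divisible by $k$. The remaining angles are attained by Theorem~\ref{thm:div}. Hence $g\in w(G_n)$. Every element of $\SO(2n+1)$ is conjugate into $\SO(2n)$, so Theorem~\ref{thm:eigen} follows.

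For $g\in G_n$, one of the elements $g$ and $-g$ has at least $n/2$ angles in $[0,\pi/2]$. This gives Theorem~\ref{thm:main}.
\end{proof}

\section{Small angles}\label{sec:small}

In this section, we prove Proposition~\ref{prop:odd} for $\theta=0$. The set $w(\Sp(1))$ is connected and contains $1$. It is not a point, as $\Sp(1)$ contains non-abelian free groups. So in the symplectic case every sufficiently small angle is attained by itself. Now let $G_n=\SO(2n)$. We treat comparable and rapidly decreasing angles separately.

\begin{lemma}\label{lem:comparable}
There are an odd integer $n$ and $\varepsilon>0$ such that, for $0<\vartheta\leq\varepsilon$, any $n$ angles in $[(1-\varepsilon)\vartheta,\vartheta]$ form an attained multiset.
\end{lemma}

\begin{proof}
Let $\mathcal O=-\mathcal O$ be the $\Ogrp(6)$-orbit of complex structures in $\mathfrak k\coloneqq\mathfrak{so}(6)$. Under $\mathfrak k\cong\mathfrak{su}(4)$, it contains the elements $\frac i2(1-4P)$, where $P$ is a projection of rank one. Five of these add up to zero, namely those which come from the vertices of a regular simplex in $\R^4$. As $\mathfrak k$ is simple, finitely many tangent spaces of $\mathcal O$ span $\mathfrak k$. Adding pairs of opposite elements, we see that for all large odd $\ell$ the sum map $\mathcal O^\ell\to\mathfrak k$ has a zero at which it is a submersion.

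Take a strip $X$ of odd width $m$ and a large prime $\ell$ such that $\Delta$ vanishes at no primitive $\ell$th root of unity. Set $Y\coloneqq X/\langle\tau^\ell\rangle$. Let $V\subseteq\mathfrak k^Y$ consist of the functions with sum zero on each row. Then $\delta$ is bijective on $V$. So the vectors $(\log\hol(c))_{c\in Y}$ of the connections $\exp(\alpha)$, for small $\alpha\in V$, form a submanifold $V'$ which is tangent to $V$ at $0$.

By the first paragraph, $\mathcal O^Y$ meets $V$ transversally at some point. Near this point, $\vartheta^{-1}V'$ converges to $V$ in the $C^1$-topology as $\vartheta\to0$. So $\vartheta^{-1}V'$ meets every product of $\Ogrp(6)$-orbits which are close enough to $\mathcal O$. The lemma follows with $n=3m\ell$.
\end{proof}

\begin{lemma}\label{lem:lacunary}
There is $\varepsilon>0$ such that positive angles $\theta_1,\dots,\theta_{k+1}$ form an attained multiset whenever $\theta_1\leq\varepsilon$ and $\theta_{i+1}\leq\varepsilon\theta_i$ for all $i$.
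\end{lemma}

\begin{proof}
Subsection~\ref{subsec:div} gives matrices $g(a),h\in\SO(2k)$, smooth in $a\in\R^k$, such that $w(g(a),h)$ rotates the $i$th coordinate plane by $a_i$. Number the planes so that the $k$th belongs to a point $c_0$ whose loop stays in the fundamental domain. As $\Delta\neq0$, some value $\alpha(c_1)$ occurs in $(\delta\alpha)(c_0)$ with a coefficient $n_0\neq0$.

Add a plane on which $g(a)$ and $h$ act trivially. Let $\xi$ be the skew matrix which has the identity as its block in position $(c_1,k+1)$ and no other non-zero block above the diagonal. For $a_i\in[\theta_i/2,2\theta_i]$ and $0\leq t\leq\theta_k$, the skew part of $w(\exp(t\xi)g(a),h)$ is
$$
Q=\begin{pmatrix}S+O(t^2)&tZ\\-tZ^\top&O(t^2)\end{pmatrix},
\qquad
S=\bigoplus_{i=1}^k\sin(a_i)\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
Here $Z$ consists of bounded $2\times2$ blocks $Z_i$, and $Z_k=n_0\cdot1+O(\varepsilon)$. All implied constants are independent of $\varepsilon$.

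Let $\varphi_1\geq\dots\geq\varphi_{k+1}$ be the angles of this word value. Their sines are the singular values of $Q$. So there is a constant $\gamma>0$ such that $\abs{\varphi_i-a_i}\leq\theta_k/4$ for $i\leq k$ and $t\leq\gamma\theta_k$. The Schur complement of the upper left block of $Q$ is a skew $2\times2$ matrix with off-diagonal entries
$$
\pm t^2\Big(\sum_{i=1}^k\frac{\det Z_i}{\sin a_i}+O(1)\Big).
$$
For small $\varepsilon$, the term $i=k$ dominates. Comparing with $\det Q=\prod_i\sin^2\varphi_i$, we obtain a constant $\gamma'>0$ such that $\varphi_{k+1}\geq\gamma'\theta_k$ for $t=\gamma\theta_k$. For $t=0$, we have $\varphi_{k+1}=0$.

Thus, if $\varepsilon\leq\gamma'$ is small, each function $\varphi_i-\theta_i$ has opposite signs on the $i$th pair of faces of the box $\prod_{i\leq k}[\theta_i/2,2\theta_i]\times[0,\gamma\theta_k]$. By the Poincar\'e--Miranda theorem, these functions have a common zero.
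\end{proof}

Now consider $M$ angles in $[0,1/M]$, for $M$ large. The angle $0$ is attained by itself, so assume that all are positive. If no $k+1$ of them satisfy the hypothesis of Lemma~\ref{lem:lacunary}, then all of them lie in $k$ intervals of the form $(\varepsilon\vartheta,\vartheta]$. In that case Lemma~\ref{lem:comparable} applies to some of them, by the pigeonhole principle. As $k+1$ is odd, this proves Proposition~\ref{prop:odd} for $\theta=0$.

\section{Non-abelian windows}\label{sec:windows}

From now on, we fix $\theta\in(0,\pi)$ and a strip $X$ of odd width $m$. We assume that Proposition~\ref{prop:odd} fails for $\theta$. So, for each $M$, there is a multiset $\Theta_M$ of $M$ angles within distance $1/M$ of $\theta$ which has no attained submultiset of odd size. All connections on $X$ will have trivial labels on the $y$-edges, and we regard them as functions on $X$.

\subsection{Linear algebra on the strip}

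Let $T$ be the shift $(T\alpha)(j)=\alpha(j-1)$. Consider functions with values in $\Q$, $\R$, or $\Fp_p$ for a large prime $p$. The matrix $A(t)$ is invertible over the fields of Laurent series in $t$ and in $t^{-1}$. So $\delta$ is surjective. Moreover, each finitely supported $f$ has a unique preimage $\delta^{-1}f$ which vanishes far to the left.

\begin{fact}\label{fact:local}
Let $b-a\geq3mr$. If $\delta\alpha=0$ on $X[a-3mr,b+3mr]$, then exactly one element of $\ker\delta$ agrees with $\alpha$ on $X[a,b]$.
\end{fact}

\begin{proof}
Multiplying by the adjugate of $A$, we see that $\alpha$ satisfies the scalar recurrence given by $\Delta$ at the positions $a-2mr,\dots,b+2mr$. So on $X[a-mr,b+mr]$ it agrees with a global solution $\alpha'$ of this recurrence. The recurrence has order at most $2mr$, so a global solution which vanishes on $X[a,b]$ is zero. This gives uniqueness, and, applied to $\delta\alpha'$, existence.
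\end{proof}

Let $\cS$ be the kernel of $\delta$ on $\R^X$. It is a finite-dimensional space which is defined over $\Q$, and $T$ acts on it invertibly. For finitely supported $f$, the function $\delta^{-1}f$ agrees far to the right with a unique element $\kappa(f)\in\cS$. The map $\kappa$ is linear, defined over $\Q$, and commutes with $T$. It is surjective: if $s_+$ is the truncation of $s\in\cS$ to the right half of the strip, then $\kappa(\delta s_+)=s$. Write $e_c$ for the indicator function of $c\in X$. Let $\Lambda\subseteq\cS$ be the group generated by the elements $2\pi\kappa(e_c)$.

\begin{fact}\label{fact:far}
For any $a\leq b$, the group $\Lambda$ is generated by the elements $2\pi\kappa(e_c)$ with $c\notin X[a,b]$.
\end{fact}

\begin{proof}
Let $\mu\in\Z[T^{\pm1}]$ be a primitive polynomial which annihilates $\cS$. Divide the additive group of $\Z[T^{\pm1}]$ by the multiples of $\mu$ and by the monomials $T^j$ with $j\notin[a,b]$. It suffices to show that this finitely generated group is trivial. A non-zero homomorphism from it to some $\Fp_q$ would give a non-zero finitely supported solution of a non-trivial linear recurrence over $\Fp_q$, which is impossible.
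\end{proof}

Set $n_1\coloneqq4mr+1$, and define
\begin{align*}
E&\coloneqq X[1,n_1], & N&\coloneqq X[1-r,n_1+r],\\
J&\coloneqq X[1-2r,n_1+2r], & N^+&\coloneqq X[1-2r-3mr,n_1+2r+3mr].
\end{align*}
We call $E$ the \emph{window}. Labels in $E$ only influence holonomies in $N$, and holonomies in $N$ only depend on labels in $J$. We have $\abs N=\abs E+2mr$. The groups
$$
L\coloneqq\{s\in\cS\mid s|_J\in2\pi\Z^J\},\qquad
L'\coloneqq\{f\in\R^N\mid(\delta^{-1}f)|_J\in2\pi\Z^J\}
$$
are lattices in $\cS$ resp.\ $\R^N$, and $L'\subseteq2\pi\Z^N$. The map $f\mapsto(\delta^{-1}f)|_J$ embeds the torus $Q\coloneqq\R^N/L'$ into $\T^J$, and the image contains $\T^E$. Hence $Q=\T^E\times Q_0$, where $Q_0$ is the torus of dimension $2mr$ formed by the elements which vanish on $E$.

\subsection{Joining abelian solutions}

Fix $\beta\in\R^X$ such that $\delta\beta$ is the constant function $\theta$. For $\eta\in(0,\pi)^{N^+}$, extend $\eta-\theta$ by zero and set $\beta_\eta\coloneqq\beta+\delta^{-1}(\eta-\theta)$. Let
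$$
\cZ_\eta\subseteq\cS/L\times Q
$$
be the set of all $(s,f)$ with the following property: the $\T$-valued function $\beta_\eta+s+\delta^{-1}f$ on $J$ can be changed on $E$ into an $\SU(2)$-valued function such that $\tr\hol(c)=2\cos\eta(c)$ for all $c\in N$. The sets $\cZ_\eta$ are compact and belong to a single semialgebraic family. Write $\cZ_\eta(s)\subseteq Q$ for the fibre over $s$.

For $U\subseteq N$, let $P_U(\eta)$ be the finite set of all $f\in Q$ such that, modulo $2\pi$, we have $f(c)=0$ for $c\notin U$ and $f(c)\in\{0,-2\eta(c)\}$ for $c\in U$. These points belong to $\cZ_\eta(s)$ for every $s$, since they give abelian connections with holonomies $\pm\eta(c)$. Let $\sgn(f)=(-1)^i$, where $i$ is the number of $c$ with $f(c)\neq0$ modulo $2\pi$.

\begin{lemma}\label{lem:localization}
Let $\abs U=2mr+1$. For every $s$ and every connected component $C$ of $\cZ_\eta(s)$, we have
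\begin{equation}\label{eq:signs}
\sum_{f\in C\cap P_U(\eta)}\sgn(f)=0.
\end{equation}
\end{lemma}

\begin{proof}
A point $(u,f)$ of the closed orientable manifold $Y\coloneqq\SU(2)^E\times Q_0$ defines a connection on $J$, which equals $u$ on $E$ and $\beta_\eta+s+\delta^{-1}f$ elsewhere. Consider the map
$$
\Phi\colon Y\to\SU(2)^{N\setminus U}\times\R^U,\qquad
\Phi=\big((\hol(c))_{c\in N\setminus U},\,(\tr\hol(c))_{c\in U}\big).
$$
It is equivariant for conjugation by $\T$. Since $\abs{N\setminus U}=\abs E-1$, the target has dimension $\dim Y-2$. Let $o$ be the $\T$-fixed point of the target with coordinates $\eta(c)\in\T$ resp.\ $2\cos\eta(c)$.

The fixed set $Y^{\T}$ is a copy of $Q$, on which $\hol(c)=\eta(c)+f(c)$. So $Y^{\T}\cap\Phi^{-1}(o)=P_U(\eta)$. The derivative of the cosine has opposite non-zero values at $\pm\eta(c)$. Hence $o$ is a regular value of the restriction $Y^{\T}\to\T^{N\setminus U}\times\R^U$ of $\Phi$, and the local degree at $f\in P_U(\eta)$ is $\sgn(f)$, up to a global sign.

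Each of the finitely many components $C$ of $\cZ_\eta(s)$ has the form $\T^E\times C_0$. So $\Phi^{-1}(o)$ is the disjoint union of the compact invariant sets
$$
Y_C\coloneqq\Phi^{-1}(o)\cap(\SU(2)^E\times C_0).
$$

We use equivariant differential forms, with equivariant parameter $\zeta$ of degree two. Near $o$, the target is the product of its fixed set with $\C^{\abs E-1}$, on which $\T$ acts with weight two. Let $\mu$ be the product of a top degree form of integral one on the first factor and an equivariant Thom form on the second, both with small support. Then $\Phi^*\mu=\sum_C\mu_C$, where the $\mu_C$ are equivariantly closed and supported in disjoint neighbourhoods of the sets $Y_C$. The total degree of $\mu_C$ is $\dim Y-2$, so $\int_Y\mu_C=0$.

The localization formula (\cite{AB}, \cite[Theorem~7.13]{BGV}) says that this integral equals the integral over $Y^{\T}$ of $\mu_C$ divided by the equivariant Euler form of the normal bundle. This bundle is $Y^{\T}\times\C^E$, with weight two, so its Euler form is a non-zero multiple of $\zeta^{\abs E}$. The Thom form restricts at the origin to a non-zero multiple of $\zeta^{\abs E-1}$. So the integral is a non-zero multiple of $\zeta^{-1}$ times the sum in \eqref{eq:signs}.
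\end{proof}

\subsection{Passing to the limit}

We need a description of the windows which is uniform over the angles we may encounter. We use the basic results of semialgebraic geometry \cite{BCR} together with the following theorem \cite{broecker,vdD}. A Hausdorff limit of compact sets from one semialgebraic family is semialgebraic, and its dimension is at most the largest dimension of these sets.

A \emph{packet} of $\Theta_M$ is a pair of functions $\vartheta,\vartheta'\colon N^+\to\Theta_M$ which together use $2\abs{N^+}$ different members of the multiset. Its \emph{mean} is $\eta=(\vartheta+\vartheta')/2$. Split $\Theta_M$, up to a bounded remainder, into disjoint packets. We will pass to subsequences and discard packets finitely many times, always in such a way that the number of packets tends to infinity with $M$. All limits over packets are understood to be uniform as $M\to\infty$.

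By compactness of the Hausdorff metric and the pigeonhole principle, we may assume that the sets $\cZ_\eta$, for the means $\eta$ of the packets, converge to a set $\cZ$. This set is semialgebraic. Set $P_U\coloneqq P_U(\theta)$, and let $P$ be the union of these sets.

Then $P\subseteq\cZ(s)$ for every $s$, and \eqref{eq:signs} holds for $P_U$ and the components of $\cZ(s)$. Indeed, for fixed $s$ we can choose a sequence of packets along which the partition of $P_U(\eta)$ by components is constant and these components converge. Their limits are connected subsets of $\cZ(s)$.

Choose nearest point maps $\pi_\eta\colon\cZ\to\cZ_\eta$ from a single semialgebraic family. They converge uniformly to the identity.

\begin{lemma}\label{lem:pieces}
There is a chain $0=W_0\subset W_1\subset\dots\subset W_H=W$ of $T$-invariant rational subspaces of $\cS$, and for $1\leq h\leq H$ there are an open box $B_h\subseteq\cS$, a vector $f_h^0\in(2\theta\Z+2\pi\Z)^N$, and an analytic map $f_h\colon B_h\times(-1,1)\to\R^N$, such that the following holds for $v_h\coloneqq\kappa(f_h-f_h^0)$.
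\begin{enumerate}[\upshape(i)]
\item For $t>0$, we have $(s,f_h(s,t))\in\cZ$. On each compact subset of $B_h\times(0,1)$, the maps $(s,t)\mapsto\pi_\eta(s,f_h(s,t))$ are continuous for all packets of $\Theta_M$, once $M$ is large.
\item We have $v_h(s,0)\in W_{h-1}$, and $W_h$ is the smallest $T$-invariant subspace which contains $W_{h-1}$ and all values of $v_h$.
\item We have $2\theta\kappa(e_c)\in W+\Lambda$ for all $c\in X$.
\item No eigenvalue of $T$ on $\cS/W$ is a root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $W_{h-1}$ has been constructed. Let $Q'\subseteq Q$ be the subtorus with Lie algebra $\R^N\cap\kappa^{-1}(W_{h-1})$. We stop if there is an $s$ such that, for every $f^0\in P$, the component of $\cZ(s)$ through $f^0$ lies in $f^0+Q'$.

\emph{The inductive step.} Suppose that we do not stop. Then for every $s$ there are $f^0\in P$ and a point of $f^0+Q'$ in the closure of $\cZ(s)\setminus(f^0+Q')$. Apply curve selection, with a semialgebraic choice depending on $s$, and then the Puiseux theorem with parameters \cite{pawlucki}. On some open box $B_h$, where $f^0$ is constant, we obtain an analytic semialgebraic map $B_h\times(-1,1)\to Q$. Its value lies in $f^0+Q'$ for $t=0$, and in $\cZ(s)\setminus(f^0+Q')$ for $t>0$. Suitable lifts to $\R^N$ give $f_h$ and $f_h^0$ such that $v_h(s,0)\in W_{h-1}$, but not all values of $v_h$ lie in $W_{h-1}$. Define $W_h$ by (ii).

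To see that $W_h$ is rational, it is enough to show that, for fixed $s$, the vectors $\partial_tf_h(s,t)$ span a rational subspace. A basis of the characters of $Q$ gives algebraic functions $u_1,u_2,\dots$ of $t$, which we view as meromorphic functions on a compact Riemann surface. A real linear form with coordinates $z_j$ annihilates our vectors if and only if $\sum_jz_j\,du_j/u_j=0$. Taking residues, this implies $\sum_jz_j\operatorname{div}(u_j)=0$. The latter system has a basis of integer solutions. For each of them, $\prod_ju_j^{z_j}$ is constant. So the two conditions are equivalent, and the annihilator is rational.

The closures of the sets of discontinuity of the maps in (i) have dimension at most $\dim\cS$ and come from one semialgebraic family. (Here we use algebraic coordinates on $\cS/L$.) After discarding packets, we may assume that they are empty or converge to a semialgebraic set of dimension at most $\dim\cS$. Shrinking $B_h$ and rescaling $t$, we arrange that $B_h\times(0,1)$ misses this set. This gives (i), and it does not change $W_h$, by analyticity.

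\emph{The last step.} The process stops at some $W$, since the dimensions increase. Consider the discrete abelian group $\mathcal A\coloneqq\cS/(W+\Lambda)$, and let $a_c\in\mathcal A$ be the class of $-2\theta\kappa(e_c)$. For a suitable $s$, the homomorphism $Q\to\mathcal A$ induced by $\kappa$ is constant on each component of $\cZ(s)$ which meets $P$. So, for every character $\chi$ of $\mathcal A$ and every $U\subseteq N$ of size $2mr+1$, equation \eqref{eq:signs} gives
$$
0=\sum_{f\in P_U}\sgn(f)\chi(\kappa(f))=[2\pi\Z^N:L']\prod_{c\in U}\big(1-\chi(a_c)\big).
$$
Hence $\chi(a_c)\neq1$ for at most $2mr$ points $c\in N$. A Haar-random character is non-trivial on a given non-zero element with probability at least $1/2$. So $a_c\neq0$ for at most $4mr$ points $c\in N$. Each row has more than $4mr$ points in $N$, and $T$ induces an automorphism of $\mathcal A$ which maps $a_c$ to $a_{\tau c}$. Thus all $a_c$ vanish, which is (iii).

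If (iv) fails, there is a non-zero rational functional $z$ on $\cS$ which vanishes on $W$ and is fixed by a power of $T$. There are only finitely many numbers $z(\kappa(e_c))$, and they are not all zero, since $\kappa$ is surjective. Scale $z$ so that they generate $\Z$. Then (iii) gives $2\theta\Z\subseteq2\pi\Z$, which contradicts $0<\theta<\pi$.
\end{proof}

\section{Closing up in odd rank}\label{sec:closing}

In this section, we construct an attained submultiset of $\Theta_M$ of odd size, and so finish the proof of Proposition~\ref{prop:odd}.

\subsection{Sheets and moves}

Let $p$ be a large odd prime. Let $\Sigma$ be the group of functions $\sigma\colon X\to\T$ with $p\sigma=0$ and $\delta\sigma=0$. By Fact~\ref{fact:local}, restriction to $J$ identifies $\ker\delta$ with a projection of the solution space of one finite system of integer equations, both over $\Q$ and over $\Fp_p$. For large $p$, this description is compatible with reduction modulo $p$. So there is an isomorphism
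$$
p^{-1}L/L\to\Sigma,\qquad\lambda\mapsto\bar\lambda,
$$
where $\bar\lambda$ is the unique element which agrees with $\lambda$ on $J$ modulo $2\pi$.

We call the elements of $\Omega\coloneqq\{1,2,3\}\times\Sigma$ \emph{sheets}, and use them to index the coordinates of the maximal torus of $G_{\abs\Omega}$. Note that $\abs\Omega$ is odd. A \emph{state} is a vector $a\in\cS^\Omega$. It stands for the abelian connection which equals $\beta+a_\omega+\sigma$ on the sheet $\omega=(i,\sigma)$. All holonomies of this connection have all angles equal to $\theta$. The state is \emph{homogeneous} if $a_{(i,\sigma)}$ only depends on $i$, and then we view it as an element of $\cS^3$.

A \emph{move} leads from a state on its left to a state on its right. It is specified by a position $j\in\Z$, a level $h\in\{1,\dots,H\}$, distinct indices $i,i'\in\{1,2,3\}$, signs $\nu,\nu'\in\{\pm1\}$, and an element $\lambda\in p^{-1}L$. We first describe it for $j=0$.

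By Lemma~\ref{lem:pieces}(iii) and Fact~\ref{fact:far}, we can fix, for each level and sign, a finitely supported function $b_\nu$ which equals $(\nu-1)\theta$ on $N^+$, has values in $2\pi\Z$ elsewhere, and satisfies
\begin{equation}\label{eq:offset}
\kappa(b_\nu+\nu f_h^0)\in W.
\end{equation}
By Fact~\ref{fact:local}, there is $s_\nu\in\cS$ such that $\nu(\beta+\delta^{-1}b_\nu)=\beta+s_\nu$ on $J$.

The move pairs $\omega=(i,\sigma)$ with $\omega'=(i',\sigma')$ whenever $\nu\sigma+\nu'\sigma'=2\bar\lambda$. It does not affect the sheets with the third index. For each pair, take a vector $f\in\R^N$, and put on the two sheets the functions
\begin{align*}
\alpha_\omega&=\beta+a_\omega+\sigma+\delta^{-1}(b_\nu+\nu f),\\
\alpha_{\omega'}&=\beta+a_{\omega'}+\sigma'+\delta^{-1}(b_{\nu'}+\nu'f).
\end{align*}
Outside $N$, their holonomies are $\pm\theta$. The new state is given by
\begin{equation}\label{eq:update}
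a_\omega^{\rm new}=a_\omega+\kappa(b_\nu+\nu f),\qquad
a_{\omega'}^{\rm new}=a_{\omega'}+\kappa(b_{\nu'}+\nu'f).
\end{equation}
Define the \emph{input} of the pair by
\begin{equation}\label{eq:input}
s=\tfrac12(s_\nu+s_{\nu'}+\nu a_\omega+\nu'a_{\omega'})+\lambda.
\end{equation}
Then there is a function $u'\colon J\to\T$ such that, on $J$,
\begin{equation}\label{eq:split}
\nu\alpha_\omega=u+u',\qquad\nu'\alpha_{\omega'}=u-u',\qquad u=\beta+s+\delta^{-1}f.
\end{equation}
Conjugating $\U(2)\subseteq G_2$ by sign changes, we get a homomorphism $\SU(2)\times\T\to G_2$ which acts on the maximal tori by $(u,u')\mapsto(\nu(u+u'),\nu'(u-u'))$. This will allow us to change $u$ inside the window to an $\SU(2)$-valued function.

To perform a move at position $j$, we translate the incoming connection by $T^{-j}$, carry out the above, and translate back. Positions of successive moves are always so far apart that their supports, including the translates of $N^+$, do not meet.

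For now, we take $f=f_h(s,t)$, where each pair has its own \emph{parameter} $t\in(0,1)$. This requires $s\in B_h$. In view of \eqref{eq:offset}, the move then has the form
\begin{equation}\label{eq:move}
\begin{aligned}
s&=\tfrac12T^{-j}(\nu a_\omega+\nu'a_{\omega'})+\lambda+\text{const},\\
a_\omega^{\rm new}&=a_\omega+\nu T^jv_h(s,t)+\text{const},\\
a_{\omega'}^{\rm new}&=a_{\omega'}+\nu'T^jv_h(s,t)+\text{const}.
\end{aligned}
\end{equation}
The constants only depend on $j,h,\nu,\nu'$, and the last two lie in $W$. A \emph{run} is a finite sequence of moves which starts from a homogeneous state, such that within each move all pairs have the same parameter. All states of a run are homogeneous.

\subsection{Steering the state}

The different pairs of a move will eventually be filled with different packets. So we need to control every sheet individually. The next lemma is the reason for allowing both signs.

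\begin{lemma}\label{lem:pairs}
Let $\mathcal C$ be a finite-dimensional space of analytic functions on $B_h$, and let $p$ be large in terms of $\mathcal C$. Let $c_\omega\in\mathcal C$, for $\omega\in\Omega$, be not all zero. Then, for any homogeneous state and any position, there is a move of level $h$ with input $s\in B_h$ such that $\nu c_\omega(s)+\nu'c_{\omega'}(s)\neq0$ for one of its pairs.
\end{lemma}

\begin{proof}
We may assume that the position is $0$. Suppose that the expression always vanishes. For a character $\psi$ of $\Sigma$, set $\varphi_i\coloneqq\sum_\sigma\psi(\sigma)c_{(i,\sigma)}$. Fix $i\neq i'$. The signs $(+,-)$ and $(-,+)$ give points $s_1,s_2\in\cS$ such that
\begin{equation}\label{eq:fourier}
\varphi_i(s_1+\lambda)=\psi(2\bar\lambda)\varphi_{i'}(s_1+\lambda),\qquad
\varphi_{i'}(s_2+\lambda)=\psi(2\bar\lambda)\varphi_i(s_2+\lambda)
\end{equation}
for $\lambda\in p^{-1}L$, whenever the argument lies in $B_h$.

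Suppose that $\varphi_i$ and $\varphi_{i'}$ are not both zero. Fix a norm on $\mathcal C\otimes\C$. By symmetry and scaling, assume that $1=\|\varphi_i\|\geq\|\varphi_{i'}\|$. As $\mathcal C$ is finite-dimensional, there is a ball on which $\abs{\varphi_i}$ is bounded from below and $\varphi\coloneqq\varphi_{i'}/\varphi_i$ has bounded $C^2$-norm. The radius and the bounds only depend on $\mathcal C$. By \eqref{eq:fourier}, we have $\abs\varphi=1+O(1/p)$ on this ball.

Let $p\lambda$ be a member of a fixed basis of $L$. The function $s\mapsto\varphi(s+\lambda)/\varphi(s)$ has gradient $O(1/p)$. It equals $\psi(2\bar\lambda)^{-1}$ on $s_1+p^{-1}L$ and $\psi(2\bar\lambda)$ on $s_2+p^{-1}L$. Hence $\psi(4\bar\lambda)=1+O(1/p^2)$. As this is a $p$th root of unity, it equals $1$. So $\psi$ is trivial.

It follows that $c_{(i,\sigma)}=c_i$ only depends on $i$. The signs $(+,+)$ show that $c_i+c_{i'}$ vanishes on the intersection of $B_h$ with a coset of $p^{-1}L$. For large $p$, this forces $c_i+c_{i'}=0$. As there are three indices, all $c_i$ vanish, a contradiction.
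\end{proof}

\begin{lemma}\label{lem:steer}
There are $\gamma>0$ and $\ell_1\in\Z$ such that the following holds for all large $p$ and every homogeneous initial state.
\begin{enumerate}[\upshape(i)]
\item To the right of any given position, there is a run such that the derivative of the final state with respect to the parameters of all individual pairs has image $W^\Omega$.
\item For every $\ell\in\Z$, there is a family of runs, supported in $X[\ell-\ell_1,\ell]$ and to the left of $\tau^\ell N^+$, such that the images of their final states under $T^{-\ell}$ cover a ball of radius $\gamma$ in a coset of $W^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use moves of level $H$ first, then moves of level $H-1$, and so on. Modulo $W_{h-1}$, a move of level less than $h$ only adds a constant to the state. So it is enough to construct, from any homogeneous state, a run of level $h$ whose derivative maps onto $(W_h/W_{h-1})^\Omega$.

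Suppose that a run of level $h$, possibly empty, has been constructed. Let $D$ be its derivative modulo $W_{h-1}^\Omega$. If $D$ is not onto, choose a non-zero functional $z=(z_\omega)$ on $(W_h/W_{h-1})^\Omega$ with $zD=0$. We show that a further move increases the rank.

By Lemma~\ref{lem:pieces}(ii), there are arbitrarily large $j$ for which the functions $z_\omega(T^jv_h)$ are not all zero. They vanish for $t=0$. So there is an integer $e\geq1$ with
$$
z_\omega(T^jv_h(s,t))=t^ec_\omega(s)+O(t^{e+1}),
$$
where the $c_\omega$ are not all zero. The coordinates of $v_h$ span a finite-dimensional space, in which only finitely many orders of vanishing occur. So the $c_\omega$ lie in a finite-dimensional space $\mathcal C$ which does not depend on $p$. Append the move at position $j$ given by Lemma~\ref{lem:pairs}, with a small parameter $t>0$.

Let $D_t$ be the derivative of the new final state with respect to the old parameters. Let $y_t$ be its derivative with respect to the parameter of the distinguished pair. Both are taken modulo $W_{h-1}^\Omega$. By \eqref{eq:move}, we have
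$$
D_t=D+O(t),\qquad zD_t=O(t^e),\qquad y_t=O(1),\qquad z(y_t)=Ct^{e-1}+O(t^e),
$$
with $C\neq0$. Let $V$ be a complement of $\ker D$. For small $t$, the map $D_t$ is injective on $V$, with uniformly bounded inverse. If $y_t=D_t\xi$ with $\xi\in V$, then $\xi=O(1)$, and so $z(y_t)=O(t^e)$. This is false for small $t$. Hence the rank has increased.

(ii) Consider first the system \eqref{eq:move} on $\cS^3$, with a single pair in each move, signs $(+,+)$, and arbitrary $\lambda\in\cS$. It does not involve $p$. The argument for (i) applies to it, because any input can be realized, and because the sums $c_i+c_{i'}$ only vanish all at once if all $c_i$ do. We obtain a fixed sequence of moves for which the map from the parameters to the final state, with values in a coset of $W^3$, is a submersion at some point.

Translate the sequence so that it ends at a fixed distance to the left of $\tau^\ell N^+$. Changing the elements $\lambda$ compensates for any change of the initial state and of the constants in \eqref{eq:move}. So, after composing with $T^{-\ell}$ and up to an additive constant, we obtain the same submersion for all initial states and all $\ell$. Now round each $\lambda$ to $p^{-1}L$. This produces actual runs, and it changes the map by $O(1/p)$, uniformly near the given point. By Brouwer's theorem, the image still contains a ball of a fixed radius.
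\end{proof}

\subsection{Proof of Proposition~\ref{prop:odd}}

Since $W$ is rational, we can fix $p$ so large that Lemma~\ref{lem:steer} holds and every ball of radius $\gamma$ in $W^3$ meets $(p^{-1}L)^3$.

\emph{A closed run.} By Lemma~\ref{lem:pieces}(iv), there is $a^0\in\cS$ such that
$$
T(\beta+a^0)-(\beta+a^0)\in W.
$$
Start with the state which equals $a^0$ on all sheets. To the right of $N^+$, perform a run as in Lemma~\ref{lem:steer}(i). Then choose a large \emph{odd} integer $\ell$, and continue with the runs from Lemma~\ref{lem:steer}(ii). Moves do not change the state modulo $W$. So, if $a^{\rm end}$ denotes the final state, the vectors
$$
\mu_i\coloneqq T^{-\ell}(\beta+a_i^{\rm end})-(\beta+a^0),\qquad i=1,2,3,
$$
lie in $W$. The triples $(\mu_1,\mu_2,\mu_3)$ cover a ball of radius $\gamma$, so we can choose the run such that $\mu_i\in p^{-1}L$. Define a permutation of $\Omega$ by $\rho(i,\sigma)\coloneqq(i,T^{-\ell}\sigma+\bar\mu_i)$. For an arbitrary initial state $a^{\rm in}$, the equations
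\begin{equation}\label{eq:closing}
T^{-\ell}(\beta+a_\omega^{\rm end})=\beta+a^{\rm in}_{\rho(\omega)}+\mu_i,\qquad\omega=(i,\sigma)\in\Omega,
\end{equation}
imply that the connection on $\tau^\ell J$ is the translate of the one on $J$, up to the permutation $\rho$ of the sheets.

\emph{Regularity.} Now keep all moves fixed. Regard all states, inputs, and parameters of individual pairs as unknowns, without requiring homogeneity. They are subject to the equations \eqref{eq:move} and \eqref{eq:closing}, and we have just found a solution. We claim that the map defining these equations is a submersion there.

Start from the state at the end of the first run and go once around the cycle. This eliminates all other states and all inputs, and leaves one equation with values in $\cS^\Omega$. By Lemma~\ref{lem:steer}(i), its derivative with respect to the parameters of the first run has image $W^\Omega$. Modulo $W^\Omega$, its derivative with respect to the state is $\Pi\otimes T^{-\ell}-1$, where $\Pi$ is a permutation matrix. This is invertible by Lemma~\ref{lem:pieces}(iv), which proves the claim. By Brouwer's theorem, every continuous system which is uniformly close enough to ours near the solution also has a solution.

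\emph{Inserting the angles.} Let $M$ be large. Assign to each sheet $\omega$ and each $c\in X[0,\ell-1]$ a member $\vartheta_\omega(c)$ of $\Theta_M$, using no member twice. Do this in such a way that, for each pair $\omega,\omega'$ of a move at position $j$, the restrictions of $\vartheta_\omega$ and $\vartheta_{\omega'}$ to $\tau^jN^+$ form a packet. Extend the functions to $N^+\cup\tau^\ell N^+$ by the rule $\vartheta_\omega(\tau^\ell c)=\vartheta_{\rho(\omega)}(c)$, and let them be $\theta$ everywhere else.

Let $\nu_\omega(c)$ be the sign of $\omega$ in the move at position $j$, if $c\in\tau^jN^+$ and $\omega$ takes part in that move. Let it be $1$ otherwise. Add to the connection on the sheet $\omega$ the function
$$
\delta^{-1}\big(\nu_\omega\cdot(\vartheta_\omega-\theta)\big).
$$
It tends to zero on finite sets as $M\to\infty$. Away from the sets $\tau^jN$ of the moves in which $\omega$ takes part, the holonomy on this sheet is now $\pm\vartheta_\omega(c)$.

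Consider a pair with packet $(\vartheta,\vartheta')$ of mean $\eta$, translated to position $0$. By Fact~\ref{fact:local}, formula \eqref{eq:split} now holds with
$$
u=\beta_\eta+s+\delta^{-1}f,
$$
provided that we add a suitable constant in $\cS$ to the right hand side of \eqref{eq:input}. On $N$, we then have $\delta u'=(\vartheta-\vartheta')/2$. Likewise, the connections on $\tau^\ell J$ and $J$ still match, provided that we add suitable constants to \eqref{eq:closing}. All these constants tend to zero as $M\to\infty$.

Finally, in \eqref{eq:update} and \eqref{eq:input}, use in place of $(s,f_h(s,t))$ the nearby lift $(s^*,f^*)$ of $\pi_\eta(s,f_h(s,t))$. By Lemma~\ref{lem:pieces}(i), the resulting system is continuous near our solution, and it converges uniformly to the original system. So it has a solution when $M$ is large.

In this solution, $(s^*,f^*)\in\cZ_\eta$ for every pair. We can therefore change $u$ inside the window to an $\SU(2)$-valued function whose holonomy at each $c\in N$ has the eigenvalues $e^{\pm i\eta(c)}$. The corresponding holonomy in $G_2$ has the angles
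$$
\eta(c)\pm\tfrac12\big(\vartheta(c)-\vartheta'(c)\big),
$$
that is, $\vartheta(c)$ and $\vartheta'(c)$. No other holonomy is affected.

We have constructed a $G_{\abs\Omega}$-connection on $X$ whose holonomy at each $c\in X[0,\ell-1]$ has the angles $(\vartheta_\omega(c))_{\omega\in\Omega}$. As $X[-r,r]\subseteq J$, Lemma~\ref{lem:close} applies, with a block permutation matrix in $G_{\abs\Omega}$ as the twist. Hence $\Theta_M$ has an attained submultiset of size $\abs\Omega m\ell$. This number is odd, which contradicts the choice of $\Theta_M$. The proof of Proposition~\ref{prop:odd}, and with it the proof of Theorems~\ref{thm:main} and~\ref{thm:eigen}, is complete. \qed

\subsection{Concluding remarks}\label{subsec:concl}

The number $k(w)$ can be computed from $w$ by following Section~\ref{sec:div}. The proof of Proposition~\ref{prop:odd} uses compactness, and we have not extracted a bound for $n(w)$ from it.

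The restriction $\theta<\pi$ is essential for our method. At $\theta=\pi$, the abelian holonomies $\theta$ and $-\theta$ coincide, so Lemma~\ref{lem:localization} has nothing to join. In $\PSp(n)$ and $\PSO(2n)$, the centre lets us avoid this angle, while in $\SO(2n+1)$ it does not. In $\SU(n)$ the twist by $-1$ from Subsection~\ref{subsec:div} is not available either. Natural test cases for the centre-free groups of these two types are the negative of a reflection in $\SO(2n+1)$ and the image of a complex reflection in $\operatorname{PSU}(n)$. We do not know whether every non-trivial word takes these values for all large $n$.

\end{document}
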